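# The exact embedding dimension of nilpotent groups and rank one symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no Cayley graph of the discrete Heisenberg group can be sphere packed in $\mathbb R^4$, answering a question of Benjamini and Curien. More generally, a group of polynomial growth of degree $Q$ that is not virtually abelian can neither be packed in $\mathbb R^Q$ nor be mapped regularly to real hyperbolic space $\mathbf H^{Q+1}$. One more dimension always suffices, up to quasi-isometry. To show this, we find the exact target dimension in Assouad's embedding theorem for these groups and for all Carnot groups. As a consequence we determine the smallest real hyperbolic space into which a complex, quaternionic or octonionic hyperbolic space coarsely embeds. For the complex hyperbolic plane it is $\mathbf H^6$.

## 1. Introduction

Graphs are connected and have bounded degree. A graph is *packable* in $\mathbb R^n$ if it is the tangency graph of a family of round balls, of arbitrary radii, with disjoint interiors.

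A map from a graph to a metric space is *regular* if it is Lipschitz and preimages of unit balls have bounded cardinality. For a symmetric space as domain, one uses a graph quasi-isometric to it. Coarse embeddings are regular.

### Previous results

Let $\Gamma$ be a finitely generated group of polynomial growth of degree $Q$.

**Lower bounds.** If $\Gamma$ is packable in $\mathbb R^n$, then $n\ge Q$ (Benjamini–Schramm [BS]; see also Pansu [P]). The same bound holds if $\Gamma$ maps regularly to $\mathbf H^{n+1}$ (see Tessera [Te]). It also holds for a rank one symmetric space mapping to $\mathbf H^{n+1}$, with $Q$ the conformal dimension of its boundary (Pansu [P], Hume–Mackay–Tessera [HMT]).

These results do not decide the critical case $n=Q$. Benjamini and Curien [BC, Question 3] asked for a proof that the Heisenberg Cayley graph is not packable, although it is 4-parabolic. Their question is printed with $\mathbb R^d$. The relevant value is $d=4$, and Remark 5.1 shows that the statement is false for large $d$.

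For Lipschitz maps into targets of polynomial growth, critical obstructions are known. Cohen and Pengitore [CP] treat Lipschitz injections between nilpotent groups of equal growth. Illingworth, Norin and Steiner [INS] treat maps from the Heisenberg group to products of four trees of linear growth.

**Upper bounds.** Assouad [A] proved that the snowflake $(X,d^\alpha)$, $0<\alpha<1$, of a doubling space embeds bi-Lipschitzly in some $\mathbb R^n$. Bonk and Schramm [BoS] deduced embeddings of hyperbolic spaces in some $\mathbf H^n$. Naor–Neiman [NN], Tao [Ta] and Ryoo [R1] control the dimension and distortion as $\alpha\to1$, but their dimensions are not sharp.

The exact dimension is known for the line [A]. For $\mathbb R^N$, dimension $N+1$ suffices when $\alpha$ is near $1$ (David–Toro [DT]), and $O(N/\alpha)$ suffices in general (Naor–Ren [NR]). See [DPT] for a survey.

### New results

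**Theorem A.** *Let $\Gamma$ be a finitely generated group of polynomial growth of degree $Q$ that is not virtually abelian. For $n\ge1$, the following are equivalent.*

1. *$n\ge Q+1$.*
2. *$\Gamma$ coarsely embeds in $\mathbb R^n$.*
3. *$\Gamma$ admits a regular map to $\mathbf H^{n+1}$.*
4. *Some graph quasi-isometric to $\Gamma$ is packable in $\mathbb R^n$.*

In particular, no Cayley graph of the Heisenberg group is packable in $\mathbb R^4$. The proof shows that a subdivision of it is packable in $\mathbb R^5$.

A finitely generated amenable group that maps regularly to a real hyperbolic space is virtually nilpotent [Te]. So Theorem A completes that classification: such a group maps regularly to $\mathbf H^{n+1}$ exactly when it has polynomial growth of degree less than $n$ or is virtually $\mathbb Z^n$.

**Theorem B.** *Let $X=\mathbf H^m_{\mathbb K}$, $m\ge2$, be a complex, quaternionic or octonionic hyperbolic space, and let $Q=(m+1)\dim_{\mathbb R}\mathbb K-2$. Then $X$ embeds quasi-isometrically in $\mathbf H^{Q+2}$. It admits no regular map, and hence no coarse embedding, into $\mathbf H^{Q+1}$.*

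**Theorem C.** *Let $(X,d)$ be a Carnot group of homogeneous dimension $Q\ge1$, or a finitely generated group of polynomial growth of degree $Q\ge 1$. For $0<\alpha<1$, the snowflake $(X,d^\alpha)$ embeds bi-Lipschitzly in $\mathbb R^n$ if and only if $n>Q/\alpha$.*

For example, the Heisenberg snowflake embeds in $\mathbb R^5$ exactly when $4/5<\alpha<1$. The case $X=\mathbb R^N$ is included. The new part of Theorem C is sufficiency. We do not optimise the distortion.

### Method

The obstruction uses the key idea of [INS]: collapse a long central segment, thicken it, and count points. In our setting the local scale of the map is uncontrolled, so the Lipschitz collapse theorem used there does not apply. We extract an energy bound and a positive-density set on which the scale is bounded below, and then apply an $\ell^2$ form of central collapse.

The embedding is a corrugation scheme in the style of Nash and Kuiper, whose corrugations follow a Peano curve. A different Nash-type iteration was used in [Ta, R1].

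### Standard facts

We use the following results of Gromov, Malcev, Bass and Guivarc'h; see [Br, DK].

A finitely generated group of polynomial growth has a torsion-free nilpotent subgroup of finite index. This subgroup is a cocompact lattice in a simply connected nilpotent Lie group $G$.

Choose a basis $X_1,\dots,X_N$ of the Lie algebra and weights $q_i\ge1$ such that $\{X_i:q_i\ge l\}$ spans the $l$-th term of the lower central series. Put
$$\Big\|\exp\sum\xi_iX_i\Big\|=\max_i|\xi_i|^{1/q_i},\qquad Q=\sum_iq_i .$$
The word metric of the lattice is comparable to $\|x^{-1}y\|$. So is a left-invariant Riemannian distance on $G$, for pairs at distance bounded away from zero. Word balls satisfy $|B_r|\asymp r^Q$.

## 2. The obstruction in the critical dimension

For a map $w$ from a graph to a Euclidean space, put $|\nabla w|(x)=\max_{y\sim x}|w(x)-w(y)|$. Call $w$ **$q$-sparse** if its fibres have bounded size and there is $A$ such that
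$$\#\{x:\ |w(x)-p|\le s,\ |\nabla w|(x)\ge t\}\le A(s/t)^q\qquad\text{for all $p$ and all }0<t\le s.\tag{2.1}$$
This condition is invariant under similarities of the target, and it becomes weaker as $q$ increases.

**Lemma 2.1.**

1. *The centres of a packing in $\mathbb R^n$ define an $n$-sparse map.*
2. *A regular map to $\mathbf H^{n+1}$, viewed as the upper half-space in $\mathbb R^{n+1}$, is $n$-sparse.*
3. *If $w$ is $q$-sparse and $g$ is a regular map between graphs, then $w\circ g$ is $q$-sparse.*

*Proof.* The fibres are bounded in each case. Let $x$ be a vertex counted in (2.1).

(1) Either $x$ or a neighbour of $x$ has a ball of radius at least $t/2$ that meets $B(p,2s)$. Such a ball contains a ball of radius $t/2$ inside $B(p,3s)$. By volume there are at most $(6s/t)^n$ of them, and degrees are bounded.

(2) The Lipschitz condition forces $w(x)$ to have height at least $ct$. The part of $B(p,s)$ at height at least $s$ has hyperbolic diameter at most $2$. For $2^j\le s$, the part at heights in $[2^j,2^{j+1}]$ is covered by $C(s/2^j)^n$ hyperbolic unit balls. Sum over $2^{j+1}\ge ct$.

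(3) Let $g$ be $\ell$-Lipschitz. Some path of at most $\ell$ edges from $g(x)$ has $w$-length at least $t$. Its first edge of $w$-length at least $t/\ell$ starts at a vertex $x'$ with $|w(x')-p|\le2s$. The map $x\mapsto x'$ has bounded fibres. ∎

**Theorem 2.2.** *A Cayley graph of a group $\Gamma$ as in Theorem A admits no $Q$-sparse map to any Euclidean space.*

By Lemma 2.1(3) we may assume that $\Gamma$ is torsion-free nilpotent of class $\nu\ge2$. Then $Q\ge4$. Fix $z\ne1$ in the last nontrivial term of the lower central series. It is central, and $|z^m|\asymp m^{1/\nu}$ for $m\ge1$.

For a vector-valued $f\in\ell^2(\Gamma)$, let $\mathcal D(f)=\sum_a\|f(\cdot\,a)-f\|_2^2$, summed over the generators. The triangle inequality gives
$$\|f(\cdot\,g)-f\|_2\le|g|\,\mathcal D(f)^{1/2}.\tag{2.2}$$

The next lemma is a version of the inequality of Austin, Naor and Tessera [ANT]; see [R2] for general nilpotent groups. We include a proof.

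**Lemma 2.3 (central collapse).**
$$\sum_{j\ge0}4^{-j}\max_{0\le m\le2^{j\nu}}\|f(\cdot\,z^m)-f\|_2^2\le C\,\mathcal D(f).$$

*Proof.* Complexify, and let $U$ be the unitary operator $f\mapsto f(\cdot\,z)$. For $l\ge0$, let $f_l$ be the spectral component of $f$ on $\{e^{i\vartheta}:\pi2^{-l-1}<|\vartheta|\le\pi2^{-l}\}$.

Since $z$ is central, the spectral projections commute with right translations. Hence $\sum_l\mathcal D(f_l)\le\mathcal D(f)$. On the $l$-th spectral set we have $|e^{i2^l\vartheta}-1|\ge1$, so (2.2) gives
$$\|f_l\|_2^2\le\|U^{2^l}f_l-f_l\|_2^2\le C4^{l/\nu}\mathcal D(f_l).$$
The sum in the lemma is at most
$$\sum_l\|f_l\|_2^2\sum_j4^{-j}\min(2,\pi2^{j\nu-l})^2 .$$
Split the inner sum at $j=l/\nu$. Since $\nu>1$, it is at most $C4^{-l/\nu}$. ∎

*Proof of Theorem 2.2.* Suppose $w$ is $Q$-sparse. Let $K$ be a large power of $2$, and let the integer $R$ be large in terms of $K$. The constants $c,C>0$ below are independent of $K$ and $R$.

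**Step 1: normalisation.** Suppose that $M$ balls of radius $1/2$ cover a ball of radius $2$ in the target. Take a smallest closed ball that contains $w(x)$ for at least $|B_R|/(2M)$ elements $x\in B_R$. Its radius is positive because the fibres are bounded. After a similarity, it is $B(0,1)$. By minimality, at least half of $B_R$ is mapped outside $B(0,2)$.

Let $\Psi$ be a fixed Lipschitz function on the target, scalar or vector-valued, that vanishes outside $B(0,3)$. For an edge $e=xy$, write $\Psi_e=|\Psi(w(x))-\Psi(w(y))|$. By (2.1), at most $Ct^{-Q}$ edges have $\Psi_e\ge t$. So the $j$-th largest value of $\Psi_e$ is at most $Cj^{-1/Q}$. Since $Q>2$, every finite set $\mathcal E$ of edges satisfies
$$\sum_{e\in\mathcal E}\Psi_e^{\,p}\le C|\mathcal E|^{1-p/Q}\qquad(p=1,2).\tag{2.3}$$

**Step 2: a set of positive density.** Let $\psi$ be 1-Lipschitz, equal to $1$ on $B(0,1)$ and to $0$ outside $B(0,2)$. Fix a geodesic word for each $g\in B_{2R}$, and use it to join $x$ to $xg$. This gives
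$$\frac{|B_R|^2}{4M}\le\sum_{x,y\in B_R}|\psi(w(x))-\psi(w(y))|\le CR\,|B_{2R}|\sum_{e\subset B_{3R}}\psi_e .$$
Thus $\sum_{e\subset B_{3R}}\psi_e\ge cR^{Q-1}$.

For a small constant $c'\in(0,1)$, the edges with $\psi_e<c'/R$ contribute at most half of this lower bound. By (2.3) with $p=1$, there are at least $cR^Q$ other edges. Consequently the set
$$E=\{x\in B_{3R}:\ |w(x)|\le2,\ |\nabla w|(x)\ge c'/R\}$$
has $|E|\ge cR^Q$.

Let $\Phi$ be a fixed Lipschitz map that equals the identity on $B(0,2)$ and vanishes outside $B(0,3)$. Let $\chi:\Gamma\to[0,1]$ be $1/R$-Lipschitz, equal to $1$ on $B_{3R}$ and to $0$ outside $B_{4R}$. Put $f=R\,\chi\cdot(\Phi\circ w)$. By (2.3) with $p=2$,
$$\mathcal D(f)\le CR^Q.\tag{2.4}$$
Since $f=Rw$ on $E$, (2.1) gives
$$\#\{x\in E:|f(x)-p|\le s\}\le Cs^Q\qquad\text{for all $p$ and all }s\ge1.\tag{2.5}$$

**Step 3: collapse and thickening.** Apply the pigeonhole principle to the $K^2$ terms of Lemma 2.3 with $\log_2K<j\le\log_2K+K^2$. For one such $j$, the integer $r=2^j/K$ satisfies
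$$\|f(\cdot\,z^m)-f\|_2^2\le Cr^2R^Q\qquad(0\le m\le(Kr)^\nu).$$
Let $T=\{z^m:0\le m\le(Kr)^\nu\}\,B_r$. Since $r$ is bounded in terms of $K$, we have $T\subset B_R$ for large $R$. By (2.2) and (2.4),
$$\|f(\cdot\,t)-f(\cdot\,t')\|_2^2\le Cr^2R^Q\qquad(t,t'\in T).\tag{2.6}$$
The balls $z^mB_r$ and $z^{m'}B_r$ are disjoint when $|m-m'|\ge Cr^\nu$. Therefore
$$|T|\ge cK^\nu r^Q.\tag{2.7}$$

**Step 4: counting.** Consider the triples $(y,t,t')\in\Gamma\times T\times T$ with $yt,yt'\in E$. All of them have $y\in B_{4R}$. By Cauchy–Schwarz, their number is at least
$$\frac{(|E||T|)^2}{|B_{4R}|}\ge c_1R^Q|T|^2 .$$
By (2.6), at most $CL^{-2}R^Q|T|^2$ triples have $|f(yt)-f(yt')|>Lr$. Fix $L\ge1$, independent of $K$ and $R$, with $CL^{-2}\le c_1/2$.

Each remaining triple is determined by $t$, by $x=yt\in E$, and by the point $x'=yt'\in E$, which satisfies $|f(x)-f(x')|\le Lr$. So (2.5) gives
$$\tfrac12c_1R^Q|T|^2\le|T|\,|E|\,C(Lr)^Q .$$
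Hence $|T|\le Cr^Q$. For large $K$ this contradicts (2.7). ∎

## 3. A family of space-filling corrugations

We need periodic curves that stretch a line by a factor $W$ and stay unit distance apart from themselves, inside a tube of the smallest possible radius, of order $W^{1/k}$. Both the stretch and the period must be allowed to vary continuously. Let $e_0$ be the first basis vector of $\mathbb R\times\mathbb R^k$.

**Lemma 3.1.** *For each $k\ge1$ there are $c_0\in(0,\frac12]$ and $C_0\ge1$ with the following property. For every $\varepsilon\in(0,\frac12)$ there are $L\ge10$ and smooth curves $\gamma=\gamma_{W,P}:\mathbb R\to\mathbb R^{1+k}$, for $W\ge1$ and $P\ge L$, such that:*

- **(a)** *$\gamma(t+P)=\gamma(t)+Pe_0$ and $\gamma_{1,P}(t)=te_0$. Both $\gamma$ and $\dot\gamma$ are locally Lipschitz in $(W,P,t)$.*
- **(b)** *$(1-\varepsilon)W\le|\dot\gamma|\le W$, $\ \dot\gamma\cdot e_0\ge0$, and $|\ddot\gamma|\le LW^2$.*
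- **(c)** *$|\gamma(t)-te_0|\le C_0W^{1/k}$.*
- **(d)** *$|\gamma(t)-\gamma(t')|\ge c_0\big(|t-t'|+\min(W|t-t'|,1)\big)$.*

*Proof.* Implicit constants in this proof depend only on $k$.

**A Peano path.** There is a self-avoiding unit-speed lattice path $p:[0,\infty)\to\mathbb R^k$ with $|p(q)|\le Cq^{1/k}$. To build it, take a path that visits all lattice points of a box and runs from $0$ to the opposite corner. Stack three copies along one axis, reflecting the middle copy in all other coordinates, and join them. This extends the path to one of the same kind in the tripled box. Start from a point and cycle through the axes.

Disjoint lattice edges are at distance at least $1$. Hence $|p(q)-p(q')|_1\ge\min(|q-q'|,1)$.

**A polygonal curve.** Start with the horizontal axis in the plane. For each integer $j\ge1$ with $2j+2\le P$, replace the segment $[2j,2j+1]$ by the other three sides of a rectangle of height
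$$(W-1)\min(1,P-2j-2).$$
Repeat this pattern with period $P$. Let $(b(s),q(s))$ be the arclength parametrisation starting from the origin, and put $\beta(s)=(b(s),p(q(s)))$.

New rectangles appear with height zero as $P$ grows, so $\beta$ is locally Lipschitz in $(W,P,s)$. It has $O(1)$ corners per unit length. Its length per period lies in $[W(P-5),WP]$.

The vertical sides of the rectangles are 1-separated and have length at most $W-1$. Therefore
$$|s-s'|\le W\big(|b(s)-b(s')|+1\big).\tag{3.1}$$
If $|b(s)-b(s')|<1$, the planar arc between the two points meets at most one vertical side, so its length is the $\ell^1$ distance between its ends. It follows that, in all cases,
$$|\beta(s)-\beta(s')|_1\ge\min(|s-s'|,1).$$
In particular, each coordinate of $\beta$ is monotone on every interval of length $1$.

**Smoothing.** Let $\tilde\beta$ be the convolution of $\beta$ with a smooth even probability density supported in $[-\zeta,\zeta]$, where $\zeta\le1/8$. Monotonicity gives $|\tilde\beta(s)-\tilde\beta(s')|_1=|s-s'|$ for $|s-s'|\le1/2$. Since $|\tilde\beta-\beta|_1\le\zeta$, we get
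$$|\tilde\beta(s)-\tilde\beta(s')|_1\ge\tfrac14\min(|s-s'|,1)\qquad\text{for all }s,s'.\tag{3.2}$$

The speed of $\tilde\beta$ lies in $[(k+1)^{-1/2},1]$, and it equals $1$ except within $\zeta$ of a corner. The curvature is $O(1/\zeta)$. Choose $\zeta$ small and then $L$ large, so that the length $\Lambda$ of one period lies in $[(1-\varepsilon)WP,WP]$.

Let $\gamma$ be the reparametrisation of $\tilde\beta$ with constant speed $\Lambda/P$ and $\gamma(0)=0$. The speed of $\tilde\beta$ is bounded below, so this preserves local Lipschitz dependence on the parameters. Thus (a) holds, and so does (b) after increasing $L$.

**Proof of (c).** The last $k$ coordinates are $O(W^{1/k})$ by the choice of $p$.

For the first coordinate, cut a period at the axial positions $2j-\frac12$. This gives $J=P/2+O(1)$ consecutive congruent pieces, each of axial length $2$ and of some length $\ell=O(W)$. The remainder has axial length $O(1)$ and length $O(W)$. In particular, $\Lambda=J\ell+O(W)$.

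Each point of the period has first coordinate $2j+O(1)$ and arclength position $j\ell+O(W)$, for some $0\le j\le J$. Its parameter is therefore
$$t=\frac P\Lambda\big(j\ell+O(W)\big)=\frac{Pj}J+O(1)=2j+O(1).$$

**Proof of (d).** If $s,s'$ correspond to $t,t'$, then $|s-s'|\ge W|t-t'|/2$. So (3.2) gives $|\gamma(t)-\gamma(t')|\ge c\min(W|t-t'|,1)$. This proves (d) when $|t-t'|\le8$. When $|t-t'|>8$, (3.1) also gives
$$|\gamma(t)-\gamma(t')|\ge|t-t'|/2-2\ge|t-t'|/4,$$
and (d) follows from the two bounds. ∎

For a unit vector $T$ with $T\cdot e_0\ge0$, let $\mathcal R(T)$ be the rotation in the plane of $e_0$ and $T$ that takes $e_0$ to $T$, with $\mathcal R(e_0)=I$. This map is smooth on the closed hemisphere. Let $C_1$ be its Lipschitz constant in operator norm.

## 4. The embedding

Let $G$ be a simply connected nilpotent Lie group of dimension $N\ge1$, with $X_i$, $q_i$, $Q$ and $\|\cdot\|$ as in Section 1.

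**Proposition 4.1.** *Let $0<\alpha<1$, $n>Q/\alpha$ and $\eta>0$. Let $S\subset G$ be finite, with $\|x^{-1}y\|\ge\eta$ for distinct $x,y\in S$. Then there is $F:S\to\mathbb R^n$ with*
$$|F(x)-F(y)|\asymp\|x^{-1}y\|^\alpha,$$
*where the constants do not depend on $S$.*

The rest of this section is the proof. Put $k=n-N\ge1$ and write $\mathbb R^n=\mathbb R^N\times\mathbb R^k$.

### 4.1 Charts and constants

For $r\ge1$, let $\log_rx\in\mathbb R^N$ be the coordinates of $\log x$ in the basis $(r^{q_i}X_i)$. Let $\omega^r=(\omega^r_1,\dots,\omega^r_N)$ be the dual left-invariant coframe, and let $d_r$ be the Riemannian distance it defines.

The structure constants in this basis are $r^{q_i+q_j-q_l}c_{ij}^l$. They are bounded uniformly in $r\ge1$, because $c_{ij}^l=0$ unless $q_l\ge q_i+q_j$. By the Baker–Campbell–Hausdorff formula, the following therefore holds for all small $h$, uniformly in $r\ge1$ and $o\in G$. On the $d_r$-ball of radius $20h$ about $o$, the chart $x\mapsto\log_r(o^{-1}x)$ is 2-bi-Lipschitz and has differential $\omega^r+O(h)$.

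Take a maximal $h$-separated set for $d_r$. Colour it with $M=M(N)$ colours so that points of the same colour are more than $8h$ apart. Normalise the functions $(2h-d_r(o,\cdot))_+$ to have sum $1$, and add up those of each colour. We obtain an $O(1/h)$-Lipschitz partition of unity $\chi_1,\dots,\chi_M$. Each $\chi_b$ vanishes outside the $2h$-balls about points of colour $b$, and the corresponding $4h$-balls are disjoint.

Take $c_0,C_0,C_1$ from Section 3, and choose the remaining constants in this order.

1. Put $\varepsilon=c_0/(24NM)$, and take $L$ from Lemma 3.1.
2. Put $\kappa=\min(\varepsilon/C_0,\,1/L)$.
3. Choose $0<\sigma\le\min\big(\frac14,\,\kappa,\,\varepsilon\kappa/(4C_1L)\big)$ so small that the number $\lambda$ defined by
$$\lambda^{(n\alpha-Q)/k}=\sigma^{-NM}\tag{4.1}$$
satisfies $\lambda^{1-\alpha}\ge2$. This is where we use $n\alpha>Q$ and $\alpha<1$.
4. Choose $h$ sufficiently small. In particular, require that $\|g\|\ge\eta$ implies $|\log_1g|>h^2$.

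Constants in $O(\cdot)$ may depend on $G,n,\alpha$ and on the choices 1–3. They never depend on $h$, $r$ or $S$.

For $x,y\in S$, the *segment* from $x$ to $y$ is the path $x\exp(t\log(x^{-1}y))$, $0\le t\le1$. Choose $r_0=\lambda^J$ so large that all these segments lie in the $d_{r_0}$-ball $U$ of radius $h$ about the identity, and so that $|\log_{r_0}(x^{-1}y)|\le h^2$ for all $x,y\in S$. All maps below are defined on $U$.

### 4.2 The induction

We construct a finite sequence of quadruples $(\theta^j,\rho_j,F_j,A_j)$. Here $\theta^j$ is a coframe, viewed as a 1-form with values in $\mathbb R^N\subset\mathbb R^n$, and $\rho_j$ is a positive function. The maps $F_j:U\to\mathbb R^n$ and $A_j:U\to SO(n)$ are locally Lipschitz. They will satisfy
$$\rho_j|dA_j|\le\varepsilon|\theta^j|,\tag{4.2}$$
$$|dF_j-A_j\theta^j|\le2\varepsilon\sum_{l\le j}|\theta^l|,\tag{4.3}$$
$$|F_{j+1}-F_j|\le\varepsilon\rho_j.\tag{4.4}$$
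Inequalities between differentials are meant along every smooth curve, at almost every time. Matrices carry the operator norm.

Start with
$$\theta^0=r_0^\alpha\omega^{r_0},\qquad\rho_0=h^2r_0^\alpha,\qquad F_0=r_0^\alpha\log_{r_0},\qquad A_0=I .$$
Then (4.2) and (4.3) hold for small $h$.

There is one *round* for each $r=\lambda^J,\lambda^{J-1},\dots,\lambda$. It uses the partition of unity for $d_r$, and has one *step* for each pair $(i,b)$ with $i\le N$ and $b\le M$. Primes denote the data after a step.

In step $(i,b)$, put
$$W=\lambda^{(q_i-\alpha)\chi_b},\qquad\theta'_i=W\theta_i,\qquad\theta'_l=\theta_l\ \ (l\ne i),\qquad\rho'=\sigma W^{-1/k}\rho .$$
A whole round multiplies $\theta_i$ by $\lambda^{q_i-\alpha}$. By (4.1), it multiplies $\rho$ by $\sigma^{NM}\lambda^{-(Q-N\alpha)/k}=\lambda^{-\alpha}$. So round $r$ starts with
$$\theta=r^\alpha\omega^r,\qquad\rho=h^2r^\alpha,\tag{4.5}$$
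and ends with the same formulas for $r/\lambda$.

The norms $|\theta^j|$ are nondecreasing in $j$, and they at least double in any $2NM$ consecutive steps. Thus (4.3) implies
$$|dF_j-A_j\theta^j|\le8NM\varepsilon\,|\theta^j|.\tag{4.6}$$
In other words, the stretching prevents relative errors from accumulating.

### 4.3 One step

Consider step $(i,b)$ of round $r$. Divide all the maps $F_j$, forms $\theta^j$ and functions $\rho_j$ by $r^\alpha$. This preserves (4.2)–(4.4). Write $\omega=\omega^r$, and measure derivatives using $d_r$. Now $\theta_l=a_l\omega_l$ with $a_l\ge1$, and $\rho\le h^2$. Put
$$\delta=\kappa W^{-1/k}\rho,\qquad P=a_ih^2/\delta .$$
Then $P\ge1/\kappa\ge L$ and $\rho'=(\sigma/\kappa)\delta\le\delta$. The explicit formulas also give:

> **(∗)** The functions $a_l$, $W$, $P$, $\rho/h^2$ and $\delta/h^2$ are $O(1/h)$-Lipschitz. They take values in a compact subset of $(0,\infty)$ that is independent of $h$, $r$ and $S$.

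Identify $\mathbb R^{1+k}$ with $\mathbb Re_i\oplus\mathbb R^k\subset\mathbb R^n$, sending $e_0$ to $e_i$, and extend the rotations $\mathcal R$ by the identity. On the $4h$-ball about a point $o$ of colour $b$, let $\phi(x)$ be the $i$-th coordinate of $\log_r(o^{-1}x)$. Then $d\phi=\omega_i+O(h)$.

On this ball put $t=P\phi/h^2$, and define
$$v=\delta\big(\gamma_{W,P}(t)-te_i\big),\qquad\Omega=\mathcal R\!\left(\frac{\dot\gamma_{W,P}(t)}{|\dot\gamma_{W,P}(t)|}\right).$$
Where $\chi_b=0$ we have $W=1$, so $v=0$ and $\Omega=I$. Extend $v$ and $\Omega$ by these values outside the balls, and set
$$F'=F+Av,\qquad A'=A\Omega .$$

Lemma 3.1(c) gives $|v|\le C_0\kappa\rho\le\varepsilon\rho$. This is (4.4).

Both $v/\delta$ and $\Omega$ are functions of $(W,P,\tau)$, where $\tau=\phi/h^2$, and they are 1-periodic in $\tau$. By Lemma 3.1(a) and (∗), their Lipschitz constants in these three variables are $O(1)$. We have $\delta=O(h^2)$ and $\delta P/h^2=a_i$. By Lemma 3.1(b), the unit tangent of $\gamma$ is $2LW$-Lipschitz in $t$. Hence
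$$dv=(\dot\gamma-e_i)\theta_i+O(h),\qquad|d\Omega|\le\frac{2C_1LW}{\delta}|\theta_i|+O(1/h)|\omega| .\tag{4.7}$$

The second estimate gives
$$\rho'|dA'|\le\big(\sigma\varepsilon+2C_1L\sigma/\kappa+O(h)\big)|\theta'|\le\varepsilon|\theta'| ,$$
which is (4.2) at the new stage.

The first estimate and Lemma 3.1(b) give $|\theta+dv-\Omega\theta'|\le(\varepsilon+O(h))|\theta'|$. Also $|(dA)v|\le\varepsilon^2|\theta|$. Now
$$dF'-A'\theta'=(dF-A\theta)+(dA)v+A(\theta+dv-\Omega\theta').$$
So the error grows by at most $2\varepsilon|\theta'|$, which gives (4.3) at the new stage. This completes the induction.

### 4.4 Distances

Let $F_*$ be the final map. Fix distinct $x,y\in S$. Regard $\xi=\log(x^{-1}y)$ as a left-invariant vector field, and put $D_j=|\theta^j_x(\xi)|$.

The ratio $D_j/\rho_j(x)$ increases with $j$. By (4.5), it equals $|\log_r(x^{-1}y)|/h^2$ at the start of round $r$. It is therefore at most $1$ initially and greater than $1$ at the end. Consider the step at which
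$$D\le\rho(x),\qquad D'>\rho'(x).$$
Say this is step $(i,b)$ of round $r$. Then $|\log_r(x^{-1}y)|\le h^2<|\log_{r/\lambda}(x^{-1}y)|$, so
$$\|x^{-1}y\|\asymp r,\tag{4.8}$$
with constants that may depend on $h$ but not on $S$.

Use the normalisation of §4.3. The segment from $x$ to $y$ has $d_r$-length at most $D\le h^2$. Along it, the functions in (∗) change by $O(D/h)$, and hence by a factor $1+O(h)$.

By (4.2), $|A-A(x)|\le2\varepsilon D/\rho(x)\le2\varepsilon$ on the segment. Write $\theta_x(\xi)=(\Delta_1,\dots,\Delta_N)$. Integrating (4.6) gives
$$\Big|F(y)-F(x)-A(x)\sum_l\Delta_le_l\Big|\le\big(8NM\varepsilon+2\varepsilon+O(h)\big)D.\tag{4.9}$$
We also have $|(A(y)-A(x))v(y)|\le3\varepsilon^2D$.

Now freeze $W,P,\delta,t$ at their values at $x$, and write $\gamma=\gamma_{W,P}$. We claim that
$$v(y)-v(x)=\delta\big(\gamma(t+\Delta_i/\delta)-\gamma(t)\big)-\Delta_ie_i+O(hD).\tag{4.10}$$
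If the segment misses the support of $\chi_b$, then $v=0$ on it and $W=1$, so (4.10) holds for any $t$.

Otherwise the segment lies in one $4h$-ball of colour $b$, and $\tau(y)=\tau(x)+\omega_i(\xi)/h^2+O(D/h)$. The quantities $W$, $P$ and $\delta/h^2$ also change by $O(D/h)$. Since $v/h^2$ is an $O(1)$-Lipschitz function of these four variables, the resulting error in $v$ is $O(hD)$. This proves (4.10).

Combining these estimates, for small $h$ we obtain
$$|F'(y)-F'(x)-A(x)Z|\le12NM\varepsilon D=\tfrac12c_0D,$$
where
$$Z=\sum_{l\ne i}\Delta_le_l+\delta\big(\gamma(t+\Delta_i/\delta)-\gamma(t)\big).$$

The two parts of $Z$ are orthogonal. Let $B$ be the norm of the first part. Then $D\le B+|\Delta_i|$ and $D'\le B+W|\Delta_i|$. By Lemma 3.1(d) and $c_0\le\frac12$,
$$|Z|\ge\tfrac12\Big(B+c_0|\Delta_i|+c_0\min(W|\Delta_i|,\delta)\Big)\ge\tfrac12c_0\big(D+\min(D',\delta)\big).$$
Both $D'$ and $\delta$ are at least $\rho'(x)$. Therefore
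$$|F'(y)-F'(x)|\ge\tfrac12c_0\rho'(x).$$

By (4.4) and $\rho_{j+1}\le\rho_j/4$, all later steps together change this distance by at most
$$2\varepsilon\big(\rho'(x)+\rho'(y)\big)\le5\varepsilon\rho'(x)\le\tfrac14c_0\rho'(x).$$
For the upper bound, (4.9) gives $|F(y)-F(x)|\le2\rho(x)$. The present step and all later ones add at most $5\varepsilon\rho(x)$. Hence
$$\tfrac14c_0\rho'(x)\le|F_*(y)-F_*(x)|\le3\rho(x).$$

Undo the normalisation. Both $\rho(x)$ and $\rho'(x)$ lie between $h^2(r/\lambda)^\alpha$ and $h^2r^\alpha$. Together with (4.8), this proves Proposition 4.1. ∎

## 5. Proofs of the theorems

### Proof of Theorem C

Suppose $n>Q/\alpha$. It suffices to embed all finite subsets of $X$ with uniform constants. A diagonal argument then embeds a countable dense subset, and the embedding extends by continuity.

For a Carnot group, choose the $X_i$ in the strata. Then $d(x,y)\asymp\|x^{-1}y\|$. Any finite set can be dilated so that Proposition 4.1 applies with $\eta=1$.

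For a finitely generated group $\Gamma$, take a finite-index subgroup $\Gamma_0$ that is a cocompact lattice in a group $G$ as above. Write $\Gamma=\bigsqcup_a\Gamma_0t_a$, and choose $g_a\in G$ with the cosets $\Gamma_0g_a$ distinct. The map $xt_a\mapsto xg_a$, for $x\in\Gamma_0$, is an injective quasi-isometry with uniformly discrete image. It is therefore bi-Lipschitz, and Proposition 4.1 applies to its image.

The converse is the standard porosity argument. Let $Y\subset\mathbb R^n$ be a bi-Lipschitz image of $(X,d^\alpha)$, and let $m\ge4$ be an integer. Suppose that every ball of radius $R/m$ inside some ball of radius $R$ meets $Y$. Then there are $y_0,\dots,y_m\in Y$ with $|y_0-y_m|\ge R/2$ and $|y_l-y_{l+1}|\le3R/m$. The triangle inequality for $d$ gives
$$R^{1/\alpha}\le Cm(R/m)^{1/\alpha},$$
which is false for large $m$.

So there is an integer $b\ge2$ such that, whenever a cube is divided into $b^n$ equal subcubes, one of them misses $Y$. By iteration, a 1-separated subset of $Y$ of diameter $R\ge1$ has $O(R^{n'})$ points, where $n'=\log_b(b^n-1)<n$. But for large $R$, the set $Y$ has 1-separated subsets of diameter at most $R$ with at least $cR^{Q/\alpha}$ points. Hence $Q/\alpha<n$. ∎

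### Proof of Theorem A

For (1)⇒(2), apply Theorem C with $Q/n<\alpha<1$. For (2)⇒(3), embed $\mathbb R^n$ as a horosphere.

Suppose (3) or (4) holds with $n\le Q$. By Lemma 2.1, a Cayley graph of $\Gamma$ has an $n$-sparse map, which is also $Q$-sparse. This contradicts Theorem 2.2. So each of (3) and (4) implies (1).

It remains to prove (1)⇒(4). Rescale the embedding from Theorem C and round it. This gives an injective map from a Cayley graph of $\Gamma$ to $\mathbb Z^n$ under which edges have length at most some $\ell$.

Fix an integer $q>2\ell+3$. Move the points of $\mathbb Z^n$ by a generic $q\mathbb Z^n$-periodic displacement of size less than $1/4$. Since $n\ge3$, any four points from distinct residue classes become affinely independent. Draw the edges as straight segments.

If two segments are within distance $1$ of each other, their distinct endpoints lie in distinct residue classes. Hence segments meet only at common endpoints. There are only finitely many such configurations up to translation. So the distances between disjoint edges, and the angles between adjacent edges, are bounded below.

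Place a ball of a fixed small radius at each vertex. Fill the rest of each edge with a chain of $m$ equal tangent balls. For large $m$, this packs the graph obtained by inserting $m$ vertices into each edge. That graph is quasi-isometric to $\Gamma$. ∎

### Proof of Theorem B

In horospherical coordinates, $X=G\times(0,\infty)$, where $G$ is a non-abelian Carnot group of homogeneous dimension $Q$. With curvature normalised to $[-4,-1]$, the standard distance formula gives
$$d_X\big((x,s),(y,t)\big)=2\log\frac{\max(d_G(x,y),s,t)}{\sqrt{st}}+O(1).$$
The same formula holds in $\mathbf H^{Q+2}=\mathbb R^{Q+1}\times(0,\infty)$.

Choose $Q/(Q+1)<\alpha<1$, and let $F:G\to\mathbb R^{Q+1}$ be given by Theorem C. As in [BoS], consider the map $(x,s)\mapsto(F(x),s^\alpha)$. It multiplies distances by $\alpha$ up to a bounded additive error, so it is a quasi-isometric embedding.

The group $G$ has rational structure constants, so it contains a cocompact lattice $\Gamma$. This lattice has growth degree $Q$ and is not virtually abelian. It acts properly by isometries on $X$, so its orbit map is a coarse embedding. A regular map $X\to\mathbf H^{Q+1}$ would therefore give a regular map $\Gamma\to\mathbf H^{Q+1}$, contrary to Theorem A. ∎

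**Remark 5.1.** Every Cayley graph of polynomial growth is itself packable in some $\mathbb R^d$, even by congruent balls. This was asked in [BS, Problem 1].

Let $\Delta$ be the degree. Scale a coarse embedding $F$ into Euclidean space so that $|F(x)-F(y)|^2\le1/\Delta$ on edges. Choose $R$ so that $|F(x)-F(y)|^2\ge2$ whenever $d(x,y)>R$. Colour the vertices and edges with finitely many colours, so that any two of them within distance $R+2$ have different colours. Assign orthonormal vectors to the colours, and write $\mathbf e_x$ and $\mathbf e_{xy}$ for the resulting vectors. Put
$$a_{xy}^2=\tfrac12\big(\Delta^{-1}+|F(x)-F(y)|^2\big),\qquad u_x=\sum_{y\sim x}a_{xy}\mathbf e_{xy}+\Big(1-\sum_{y\sim x}a_{xy}^2\Big)^{1/2}\mathbf e_x .$$
The points $(F(x),u_x)$ have squared distance exactly $2-1/\Delta$ for adjacent pairs, and at least $2$ for all other pairs. They are the centres of the required packing. We do not determine the least $d$ for an individual, unsubdivided Cayley graph.
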